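# Multichromatic origins: $\chi(\mathbb R^3)\ge 9$, $\chi(\mathbb R^4)\ge 14$, and Euclidean Ramsey theory without measurability

Claude

*Autonomous unpublished manuscript*

**Abstract.** We raise the lower bounds for the chromatic numbers of $\mathbb R^3$ and $\mathbb R^4$ from 7 and 11 to 9 and 14. We also show that every finite colouring of $\mathbb R^d$ can be replaced by a measurable one without creating a new coloured simplex on at most $d$ vertices. Hence Bourgain's simplex theorem holds for arbitrary finite colourings. Finally, we prove the bold bouquet conjecture of Frankl, Hubai and Pálvölgyi.

## 1. Introduction

Let $\chi(\mathbb R^d)$ be the least number of colours in a colouring of $\mathbb R^d$ with no monochromatic pair at distance 1. Frankl, Hubai and Pálvölgyi [7] proposed to bound it by finding a point that behaves as if it had several colours. In the plane they formulated this as a conjecture about bouquets of circles. In $\mathbb R^d$ they suggested that a "$d$-chromatic origin" might be available. We carry out a version of this programme.

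### Previous results

OpenAI [12] proved $\chi(\mathbb R^2)\ge6$. That proof passes to measurable colourings through a rigidity theorem for the algebraic plane.

In dimension three, Nechushtan [10] proved $\chi(\mathbb R^3)\ge 6$. For measurable colourings, de Oliveira Filho and Vallentin [11] obtained 7. In dimension four the best measurable bound was 11, due to DeCorte, de Oliveira Filho and Vallentin [5].

Davies [4] showed that the ordinary and measurable chromatic numbers agree for $d\ge4$. His theorem allows finitely many forbidden distances with rational squares. Koshelev, Kupavskii and Voronov [8] proved the equality for the unit distance in $\mathbb R^3$. Thus the best known bounds were $\chi(\mathbb R^3)\ge7$ and $\chi(\mathbb R^4)\ge11$.

### New results

**Theorem A.** $\chi(\mathbb R^3)\ge9$ and $\chi(\mathbb R^4)\ge14$.

Both bounds are new even for measurable colourings.

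**Theorem B.** Let $d\ge2$. For every colouring $c:\mathbb R^d\to[k]$ there is a Lebesgue measurable colouring $c':\mathbb R^d\to[k]$ with the following property. Whenever $x_1,\dots,x_n$ are affinely independent and $n\le d$, some rigid motion $T$ satisfies $c(Tx_j)=c'(x_j)$ for all $j$.

There is no arithmetic condition on the side lengths, and one colouring $c'$ serves for all simplices.

**Corollary C.** Let $d\ge2$.

1. For every set $D\subset(0,\infty)$ of forbidden distances, $\mathbb R^d$ has a proper $k$-colouring if and only if it has a measurable one.
2. Every finite colouring of $\mathbb R^d$ has a colour class which, for every nondegenerate simplex $\Delta$ on at most $d$ vertices, contains a congruent copy of $\lambda\Delta$ for all sufficiently large and all sufficiently small $\lambda>0$.

*Proof.* Part 1 is the case $n=2$ of Theorem B. For part 2, take a class of $c'$ of positive upper density. It contains all large dilates of $\Delta$ by Bourgain's theorem [1], and all small dilates by the Lebesgue density theorem. ∎

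In particular, in every finite colouring of the plane one colour realises all large distances. This extends Davies's odd-distance theorem [3]. For algebraic distances it follows readily from [12], so the new part is the transcendental case. That case disproves Bukh's conjecture [2] that algebraically independent distances can always be avoided with boundedly many colours.

A *bouquet* is a finite family of unit circles through a common point $O$. It is *bold* if some colour other than that of $O$ appears on each circle.

**Theorem D** (Conjecture 1 of [7]). Every colouring of the plane with finitely many, but at least two, colours contains a bold congruent copy of every bouquet.

In [7] this was proved for lattice-like bouquets and proper colourings.

Section 2 proves Theorem A for measurable colourings using only classical analysis and topology. The general case follows from Theorem B, or from [4, 8]. Theorems B and D use one recent result, the rigidity theorem of [12], stated in Section 3. We do not decide whether $\chi(\mathbb R^2)$ is 6 or 7.

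## 2. Lower bounds for measurable colourings

Write $S(y)$ for the unit sphere about $y$, and $\sigma$ for the uniform probability measure on $S(0)$. A *continuum* is a compact connected set with more than one point. For a continuum $\Gamma$, define the open set
$$W(\Gamma)=\{z:\ \min_{x\in\Gamma}|z-x|<1<\max_{x\in\Gamma}|z-x|\}.$$
Each point of $W(\Gamma)$ lies on $S(x)$ for some $x\in\Gamma$.

We shall find continua $\Gamma$ such that several colours are unnecessary on $W(\Gamma)$, and then repeat the argument inside $W(\Gamma)$. Multichromatic points were used by Falconer [6], and iteratively for thickened spaces in [13]. Connected interfaces are used in the plane in [12].

### 2.1 Set-up

Let $d\ge3$. Call a measurable set $A$ *independent* if
$$\iint 1_A(x)1_A(x+u)\,d\sigma(u)\,dx=0.$$
Fix a measurable proper $k$-colouring. By exhaustion, enlarge each class to an independent set $A_i$ that is maximal modulo null sets. Put $F_i=\sigma*1_{A_i}$. Then
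$$A_i=\{F_i=0\}\quad\text{up to a null set.}$$
Indeed, $F_i=0$ a.e. on $A_i$, and any measurable subset of $\{F_i=0\}$ of diameter less than 1 can be added to $A_i$.

An open set is *covered by* $L\subset[k]$ if almost all of it lies in $\bigcup_{i\in L}A_i$.

**Lemma 1.** Each $F_i$ lies in $W^{1,d-1}_{\rm loc}(\mathbb R^d)$.

*Proof.* Locally we may replace $A_i$ by a bounded set. Put $s=(d-1)/2$. Since $\hat\sigma(\xi)=O(|\xi|^{-s})$, we have $F_i\in H^s$. This settles $d=3$.

For $s>1$, take the Littlewood–Paley decomposition $F_i=\sum_{j\ge0}P_jF_i$. The function $M=\sup_j2^{j(s-1)}|\nabla P_jF_i|$ lies in $L^2$. Since $F_i$ is bounded,
$$|\nabla F_i|\le\sum_j\min(C2^j,\,2^{-j(s-1)}M)\le C'M^{1/s}\in L^{2s}.\qquad∎$$

Write $v^\varepsilon(z)$ for the mean of $v$ on the ball $B(z,\varepsilon)$. If a Sobolev function $v$ has zero trace on a unit sphere through $z$, within this ball, then for small $\varepsilon$
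$$|v|^\varepsilon(z)\le C\varepsilon\,|\nabla v|^\varepsilon(z).\tag{1}$$
To see this, restrict $v$ to either side of the sphere, extend by zero, and apply Poincaré's inequality.

### 2.2 Removing $n+1$ colours

Put $r_n=\sqrt{n/(2n+2)}$. By Jung's theorem, a set of diameter $t$ in $\mathbb R^n$ lies in a closed ball of radius $tr_n$.

An *$n$-patch* is the graph of a real Lipschitz function over a closed $n$-ball of radius greater than $r_n$, in orthonormal coordinates on an $(n+1)$-dimensional affine subspace $E\subset\mathbb R^d$.

**Proposition 2.** Let $2\le n\le d-1$. Suppose that an open set $\Omega\subset\mathbb R^d$ is covered by $L$ and contains an $n$-patch in $E$. Then every neighbourhood of the patch in $E$ contains a continuum $\Gamma$ such that $\Omega\cap W(\Gamma)$ is covered by $L\setminus J$, for some $J\subset L$ with $|J|=n+1$.

*Proof.* **Step 1: closed sets of multichromatic points.** For $J\subset L$, put
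$$m_J=\min_{l\in L\setminus J}F_l,\qquad v_J=\min\big(1,\operatorname{dist}(\cdot,\Omega^c)\big)\,m_J,$$
with the convention $m_L=1$. These functions lie in $H^1_{\rm loc}$. Almost every point with $v_J>0$ lies in $\Omega$ and in no $A_l$ with $l\in L\setminus J$. Hence
$$0\le v_J\le\sum_{i\in J}1_{A_i}\quad\text{a.e.}$$

Let $N_J(y)$ be the mean of the trace of $v_J$ on $S(y)$. The trace operator is bounded and translation is continuous in $H^1_{\rm loc}$, so $N_J$ is continuous. By mollification, $N_J=\sigma*v_J$ a.e. Therefore
$$0\le N_J\le\sum_{i\in J}F_i\quad\text{a.e.}\tag{2}$$
Let $I_J$ be the closed set $\{N_J=0\}$. For $y\in I_J$, the function $m_J$ has zero trace on $S(y)\cap\Omega$.

Suppose that $\Gamma\subset I_J$ is a continuum. Then (1) applies to $m_J$ at every $z\in\Omega\cap W(\Gamma)$. At Lebesgue points of $m_J$ and $|\nabla m_J|$ it gives $m_J(z)=0$. Thus $\Omega\cap W(\Gamma)$ is covered by $L\setminus J$.

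Put $I=\bigcup_{|J|=n+1}I_J$. It suffices to find a continuum in $I$ in the given neighbourhood. Indeed, one of the finitely many closed sets $I_J$ then has interior relative to that continuum, and every nonempty open subset of a continuum contains a continuum.

**Step 2: a separating hypersurface.** Let the patch be the graph of $p$ over the ball $D\subset\mathbb R^n$ of radius $R>r_n$ centred at 0. Put $Z=D\times[0,1]$ and
$$\Phi(x,t)=(x,p(x)+\beta t)\in E.$$
Take $\beta>0$ so small that $\Phi(Z)$ lies in $\Omega$ and in the given neighbourhood. Suppose, for a contradiction, that $\Phi^{-1}(I)$ contains no continuum.

This compact set is then totally disconnected. It splits into two disjoint compact sets, one missing the top of $Z$ and the other missing the bottom. So there is a smooth function $h$ on $\mathbb R^{n+1}$ that is negative on the bottom, positive on the top, and nonzero on $\Phi^{-1}(I)$. By Sard's theorem we may take 0 to be a regular value.

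Put $P=Z\cap\{h=0\}$. The compact set $\Phi(P)$ misses $I$, and it can be covered by $O(\varepsilon^{-n})$ balls of radius $\varepsilon$.

Choose $\gamma\in(0,1)$ with
$$(1+\gamma)r_n<R,\qquad \operatorname{dist}(\Phi(P),I)>2\gamma,\qquad \operatorname{dist}(\Phi(Z),\Omega^c)>3\gamma.$$
Let $U$ be the open $2\gamma$-neighbourhood of $\Phi(Z)$ in $\mathbb R^d$.

The function $N_J$ is bounded away from zero on the compact set $\{z\in\overline U:\operatorname{dist}(z,I_J)\ge\gamma\}$. Averaging (2), we obtain $\eta\in(0,1)$ such that, for all small $\varepsilon$, all $z\in U$ and all $J\subset L$,
$$F_i^\varepsilon(z)<\eta\ \text{ for all }i\in J\quad\Longrightarrow\quad\operatorname{dist}(z,I_J)<\gamma.\tag{3}$$
Fix numbers $0<\eta_1<\dots<\eta_{n+1}=\eta$.

**Step 3: good points.** Put $H=\sum_i|\nabla F_i|$, and consider the open set
$$G=\{z\in U:\varepsilon H^\varepsilon(z)<\tau\}.$$
For $z\in G$, Poincaré's inequality gives
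$$\Big|m_J^\varepsilon(z)-\min_{l\in L\setminus J}F_l^\varepsilon(z)\Big|\le C\tau.$$
We have $m_\emptyset=0$ a.e. on $\Omega$. Using (1) as well, fix $\tau>0$, independently of $\varepsilon$, so small that
$$\min_{l\in L}F_l^\varepsilon<\eta_1\quad\text{on }G,\tag{4}$$
$$\min_{l\in L\setminus J}F_l^\varepsilon<\eta_1\quad\text{on }G\cap S(y),\text{ for every }y\in I_J.\tag{5}$$
As before, an empty minimum equals 1.

We claim that for small $\varepsilon$ there is $a\in B(0,\gamma)$ with $\Phi(P)+a\subset G$. Cover $\Phi(P)$ by $O(\varepsilon^{-n})$ balls $B(z_j,\varepsilon)$ with $z_j\in\Phi(P)$. If $a$ fails, then $\varepsilon H^{2\varepsilon}(z_j+a)\ge2^{-d}\tau$ for some $j$. For small $\varepsilon$, the values $H\le\varepsilon^{-1/2}$ contribute less than half of this bound. By Markov's and Jensen's inequalities, the set of such $a$, for one fixed $j$, has measure at most
$$C\tau^{-n}\varepsilon^n\int_{U\cap\{H>\varepsilon^{-1/2}\}}H^n=o(\varepsilon^n).$$
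Here we used Lemma 1 and $n\le d-1$. Summing over $j$ proves the claim. Fix such $\varepsilon$ and $a$.

**Step 4: a cover by small sets.** For $J\subset L$ with $1\le|J|\le n$, define the open set
$$O_J=\{z\in G:\ F_i^\varepsilon(z)<\eta_{|J|}\ \ (i\in J),\quad F_l^\varepsilon(z)>\eta_{|J|}\ \ (l\in L\setminus J)\}.$$
These sets have three properties.

*Each point lies in at most $n$ of them.* Distinct sets $J$ of equal size give disjoint sets $O_J$.

*They cover $\Phi(P)+a$.* Let $z\in\Phi(P)+a$. Then $\operatorname{dist}(z,I)>\gamma$, so by (3) at most $n$ of the values $F_i^\varepsilon(z)$, $i\in L$, are below $\eta$. Let $s$ be the largest index such that at least $s$ values are below $\eta_s$. By (4) it exists, and $s\le n$. By maximality, exactly $s$ values are below $\eta_s$ and the others are at least $\eta_{s+1}$. So $z$ lies in some $O_J$.

*Their components have diameter at most $1+\gamma$.* Let $z\in O_J$. By (3) there is $y\in I_J$ with $|y-z|<\gamma$. By (5), $O_J$ misses $S(y)$. Hence the component of $z$ lies in $B(y,1)\subset B(z,1+\gamma)$.

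**Step 5: the contradiction.** Pull these components back by $\Phi+a$, and choose a finite subcover $Y_1,\dots,Y_q$ of $P$. By Jung's theorem, the projection of $Y_j$ to $D$ lies within distance $R'=(1+\gamma)r_n<R$ of some point $c_j\in\mathbb R^n$.

Take a subordinate partition of unity $(\lambda_j)$ and put $\theta=\sum_j\lambda_jc_j$. Then $|\theta(x,t)-x|\le R'$ on $P$. By Tietze's theorem, extend $\theta$ continuously to $Z$ with the same bound.

Each point of $P$ lies in at most $n$ sets $Y_j$. So $\theta(P)$ lies in finitely many simplices of dimension at most $n-1$, and we can choose $b\notin\theta(P)$ with $|b|<R-R'$.

The vector field $(\theta-b,h)$ points strictly outwards on the side, top and bottom of $Z$. By Brouwer's theorem it has a zero. That zero is a point of $P$ at which $\theta=b$, a contradiction. ∎

### 2.3 Two geometric lemmas

**Lemma 3.** Let $\Gamma$ be a continuum in an affine subspace $E$. For all but countably many $x\in\Gamma$, the set $(S(x)\cap E)\setminus W(\Gamma)$ lies in a hyperplane of $E$ through $x$.

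We call such points $x$ *regular*.

*Proof.* Work in $E$. Let $T_x$ be the set of limits of $(y-x)/|y-x|$ as $y\to x$ in $\Gamma\setminus\{x\}$. Consider the convex cone
$$C_x=\{u:u\cdot t\le0\text{ for all }t\in T_x\}.$$
If $x+u\in S(x)\setminus W(\Gamma)$, then $x$ is a nearest or a farthest point of $\Gamma$ from $x+u$. Hence $u\in C_x\cup(-C_x)$.

If $C_x$ lies in no hyperplane, it has a rational interior point $u$. Then $u\cdot t<0$ for all $t\in T_x$, so $x$ is a strict local maximum of $y\mapsto u\cdot y$ on $\Gamma$. Each rational $u$ has only countably many strict local maxima. ∎

**Lemma 4.** Let $\Sigma\subset\mathbb R^d$ be a circle in which a unit chord subtends the central angle $\alpha$, where $m\alpha\notin2\pi\mathbb Z$ for $1\le m\le12$. If an open set $\Omega$ contains all but at most six points of $\Sigma$, then $\Omega$ is not covered by two colours.

*Proof.* Suppose that independent sets $A$ and $A'$ cover $\Omega$ a.e. Let $z,z'\in\Omega$ be at distance 1. For every unit vector $u$ near $z'-z$,
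$$1_A(x+u)=1-1_A(x)\quad\text{for a.e. }x\text{ near }z.$$
This holds for almost every such $u$ by independence, and then for all of them by continuity of translation in $L^1_{\rm loc}$.

Thus $1_A$ is locally invariant, near $z$, under the differences $u-u'$ of such vectors. The differences with $u\ne u'$ form a symmetric open set, so sums of two of them fill a neighbourhood of 0. Hence $1_A$ is a.e. constant near $z$, and takes the opposite value near $z'$.

For all but at most twelve points $z\in\Sigma$, both $z$ and its rotation by $\alpha$ lie in $\Omega$. So the local value of $1_A$ is a step function on $\Sigma$ with at most twelve jumps, and rotation by $\alpha$ reverses its values. Its set of jumps is therefore nonempty and invariant under this rotation. This contradicts the assumption on $\alpha$. ∎

The angles $\arccos\frac13$ and $\arccos\frac14$ are irrational multiples of $\pi$. So Lemma 4 applies to every $\alpha$ sufficiently close to either of them.

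### 2.4 Proof of Theorem A for measurable colourings

Let $d\in\{3,4\}$. Apply Proposition 2 to $\mathbb R^d$, with $n=d-1$ and a flat patch. We obtain $\Gamma_1$ such that $\Omega_1=W(\Gamma_1)$ is covered by $k-d$ colours.

Choose a regular point $x_1\in\Gamma_1$. Then $\Omega_1$ contains an open hemisphere of $S(x_1)$. A closed cap of this hemisphere, lying over a ball of radius $0.9$, is a $(d-1)$-patch. Proposition 2 gives a continuum $\Gamma_2$, as close to $S(x_1)$ as we wish, such that
$$\Omega_2=\Omega_1\cap W(\Gamma_2)\quad\text{is covered by }k-2d\text{ colours.}$$

Choose a regular point $x_2\in\Gamma_2$. The sphere $\Sigma_2=S(x_1)\cap S(x_2)$ has radius as close to $\sqrt3/2$ as we wish. It spans the bisector hyperplane $E$, which contains neither $x_1$ nor $x_2$. Hence $\Sigma_2\setminus\Omega_2$ lies in two hyperplanes $Q_1,Q_2$ of $E$.

**The case $d=3$.** Here $\Sigma_2$ is a circle with at most four points outside $\Omega_2$. Its unit chords subtend an angle close to $\arccos\frac13$. Lemma 4 gives $k-6\ge3$.

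**The case $d=4$.** Here $\Sigma_2$ is a 2-sphere. Take a great circle whose plane contains the normal directions of $Q_1$ and $Q_2$. It meets $Q_1\cup Q_2$ in at most four points, so it has an open arc of $90^\circ$ missing both planes. The open cap of angular radius $45^\circ$ with this arc as a diameter also misses both planes, because each normal coordinate has the same range on the cap as on the arc.

The concentric closed cap of angular radius $44^\circ$ is a 2-patch in $\Omega_2$, since
$$\tfrac{\sqrt3}{2}\sin44^\circ>0.6>\tfrac1{\sqrt3}=r_2.$$
Proposition 2 gives $\Gamma_3\subset E$, as close to $\Sigma_2$ as we wish, such that $\Omega_3=\Omega_2\cap W(\Gamma_3)$ is covered by $k-11$ colours.

For $x_3\in\Gamma_3$, the circle $\Sigma_3=\Sigma_2\cap S(x_3)$ has radius close to $\sqrt{2/3}$. In particular its plane does not contain $x_3$. A given circle lies on at most two unit spheres of $E$. So we can choose $x_3$ regular in $E$, with $\Sigma_3$ contained in neither $Q_1$ nor $Q_2$.

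Then at most six points of $\Sigma_3$ lie outside $\Omega_3$. Its unit chords subtend an angle close to $\arccos\frac14$. Lemma 4 gives $k-11\ge3$. ∎

## 3. Automatic continuity

In this section, positive definite functions are defined on the discrete group $\mathbb R^d$. No measurability is assumed. Call such a function *tame* if it agrees, off the origin, with a continuous function on $\mathbb R^d$.

Let $\mathbb A\subset\mathbb C$ be the field of algebraic numbers, viewed as a discrete additive group. Let $\mathcal C\subset\widehat{\mathbb A}$ be the $\sigma$-compact set of characters $a\mapsto e^{i\operatorname{Re}(a\xi)}$, $\xi\in\mathbb C$. We use the following result, which has a Lean-checked proof (see [9]).

**Rigidity theorem** ([12, Theorem 2.3]). Let $\nu$ be a Borel probability measure on $\widehat{\mathbb A}$, invariant under multiplication by all algebraic numbers of modulus 1. If $\nu(\mathcal C)=0$, then $\nu$ is Haar measure.

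We first pass from algebraic distances to all distances.

**Proposition 5.** Every rotation-invariant positive definite function $\varphi$ on $\mathbb C$ is tame.

*Proof.* By Bochner's theorem, $\varphi(z)=\int\chi(z)\,d\nu(\chi)$ for a finite Radon measure $\nu$ on the dual of the discrete group $\mathbb C$. This measure is invariant under the maps $R_u\chi=\chi(u\,\cdot)$, $|u|=1$.

Let $B_z$ be the Borel set of those $\chi$ for which there is $\xi_z(\chi)\in\mathbb C$ with
$$\chi(az)=e^{i\operatorname{Re}(a\xi_z(\chi))}\quad\text{for all }a\in\mathbb A.$$
For fixed $\chi$, the set $V(\chi)=\{z:\chi\in B_z\}$ is a vector space over $\mathbb A$, and $z\mapsto\xi_z(\chi)$ is linear on it.

Push $\nu$ forward by $\chi\mapsto\chi(z\,\cdot)|_{\mathbb A}$. By the rigidity theorem, the part of this measure outside $\mathcal C$ is a multiple of Haar measure. Hence
$$\varphi(z)=\int_{B_z}\chi(z)\,d\nu.\tag{6}$$

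**Claim.** If $|u|=1$, then $\nu(B_z\setminus B_{uz})=0$.

Suppose not. By Poincaré recurrence, there is $N\ge1$ such that
$$Y=(B_z\cap B_{u^Nz})\setminus B_{uz}$$
has positive measure. Since $u\ne1$, we can write $u=(t-i)^2/(t+i)^2$ with $t$ real and nonzero. For positive integers $p$, put $w_p=(t-ip)/(t+ip)$.

Among infinitely many rotated copies of a set of positive measure, some two meet in positive measure. Apply this $N+1$ times, each time to the intersection obtained so far. We get integers $p_1<q_1<\dots<p_{N+1}<q_{N+1}$ and a character $\chi$ such that
$$R_{\rho_J}\chi\in Y\quad\text{for all }J\subset[N+1],\qquad\text{where }\rho_J=\prod_{j\in J}w_{p_j}/w_{q_j}.$$
Thus $V(\chi)$ contains all $\rho_Jz$ and all $u^N\rho_Jz$, but not $uz$. We obtain a contradiction by proving
$$u\in\operatorname{span}_{\mathbb A}\{\rho_J,\ u^N\rho_J:\ J\subset[N+1]\}.\tag{7}$$

Treat $t$ as a variable. Let $\Lambda_s$ be the $\mathbb A$-span of $t^{-s},\dots,t^s$. Put $h_j=t+p_jq_j/t$ and $b_j=i(q_j-p_j)$, so that
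$$w_{p_j}/w_{q_j}=(h_j+b_j)/(h_j-b_j).$$
Let $Q=\prod_j(h_j-b_j)\in\Lambda_{N+1}$. The elements $Q\rho_J$ span the same space as the products $\prod_{j\in J}h_j$.

For $1\le s=|J|\le N$, such a product is congruent to $t^s+(\prod_{j\in J}p_jq_j)t^{-s}$ modulo $\Lambda_{s-1}$. The numbers $p_jq_j$ are distinct, so two choices of $J$ give different coefficients of $t^{-s}$. By induction on $s$, the span of the $Q\rho_J$ contains $\Lambda_N$.

Put $A=(t-i)^2/t$ and $B=(t+i)^2/t$, so that $u=A/B$ and $A-B=-4i$. The polynomials $(t\pm i)^{2N}$ are coprime, so a dimension count gives $B^N\Lambda_N+A^N\Lambda_N=\Lambda_{2N}$. Now
$$(u-1)QB^N=-4iQB^{N-1}\in\Lambda_{2N}.$$
Hence $(u-1)Q\in\Lambda_N+u^N\Lambda_N$. Since $\rho_\emptyset=1$, this proves (7) and the claim.

For $z\ne0$, every complex number is a finite sum of numbers of modulus $|z|$. So the claim shows that each $B_z$ with $z\ne0$ equals $B_1$ up to a null set. By (6), $\varphi$ agrees off the origin with the positive definite function
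$$\varphi_0(z)=\int_{B_1}\chi(z)\,d\nu.$$

If $|z|\le2/m$, write $mz=u+u'$ with $|u|=|u'|=1$. Then $\xi_z=(\xi_u+\xi_{u'})/m$ a.e. on $B_1$. Both $\xi_u$ and $\xi_{u'}$ have the same distribution there as $\xi_1$. Therefore
$$|\varphi_0(z)-\varphi_0(0)|\le2\int_{B_1}\min(2,|\xi_1|/m)\,d\nu\longrightarrow0\quad(m\to\infty).$$
A positive definite function that is continuous at 0 is continuous everywhere. ∎

**Lemma 6.** Let $(f_x)_{x\in\mathbb R^d}$ be vectors in a Hilbert space with $\langle f_x,f_y\rangle=\varphi(x-y)$. Suppose that $\varphi$ agrees off the origin with a continuous function $\varphi_0$. Then the weak limit $g_x=\lim_{y\to x,\,y\ne x}f_y$ exists, and $\langle g_x,g_y\rangle=\varphi_0(x-y)$. In particular, $x\mapsto g_x$ is norm continuous.

*Proof.* The vectors $f_y$ are bounded. For each $z$, we have $\langle f_y,f_z\rangle\to\varphi_0(x-z)$ as $y\to x$ with $y\ne x$. So the weak limit exists and $\langle g_x,f_z\rangle=\varphi_0(x-z)$. Now take the limit in $z$. ∎

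For $d\ge3$ the discrete rotation group is not amenable, so we cannot average over it. Finitely many planar averages turn out to suffice.

Let $K_j$ be the group of rotations in the plane $\Pi_j=\operatorname{span}(e_j,e_{j+1})$ that fix $\Pi_j^\perp$ pointwise. Fix an invariant mean on the discrete abelian group $K_j$. Let $M_j\varphi(x)$ be the mean of $\varphi(Rx)$ over $R\in K_j$, and put $M=M_{d-1}\cdots M_1$.

**Proposition 7.** For every positive definite $\varphi$ on $\mathbb R^d$, the function $M^d\varphi$ is tame.

*Proof.* First let $\psi$ be positive definite and $K_j$-invariant. Write $\psi(x)=\langle U_xv,v\rangle$ in a unitary representation of $\mathbb R^d\rtimes K_j$, with $v$ fixed by $K_j$.

Let $\mathcal H_c$ be the closed subspace of vectors $w$ for which $x\mapsto U_xw$ is continuous on $\Pi_j$. It is invariant. So $v=v'+v''$, where $v'\in\mathcal H_c$ and $v''\perp\mathcal H_c$ are both fixed by $K_j$.

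Let $w\perp\mathcal H_c$ be any $K_j$-fixed vector. Apply Proposition 5 and Lemma 6 to $(U_xw)_{x\in\Pi_j}$. The limit $g_0$ lies in both $\mathcal H_c$ and $\mathcal H_c^\perp$, so it is zero. Hence $\langle U_xw,w\rangle=0$ for $x\in\Pi_j\setminus\{0\}$. By polarisation,
$$\langle U_xU_hv'',v''\rangle=0\qquad(x\in\Pi_j\setminus\{0\},\ h\in\Pi_j^\perp).$$
Thus $\psi=\psi'+\psi''$, where $\psi''$ is bounded and supported on $\Pi_j^\perp$, and $\psi'(x)=\langle U_xv',v'\rangle$. The function $\psi'$ is continuous on $\Pi_j+V$ for every subspace $V$ on which $\psi$ is continuous.

The operator $M_j$ does not change values on $\operatorname{span}(e_1,\dots,e_{j-1})$. Apply the decomposition for $j=1,\dots,d-1$ in turn. It follows that $M\varphi$ is a continuous positive definite function plus finitely many bounded functions, each supported on a proper subspace.

Further averaging preserves continuity of the first term. If $\psi$ is supported on a subspace $V$, then $M_j\psi$ is supported on the subspace $\{x:K_jx\subset V\}$ of $V$. This is because a circle not contained in $V$ meets it in at most two points.

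No nonzero proper subspace is invariant under all the $K_j$. So each application of $M$ lowers the dimension of every nonzero supporting subspace. After $d-1$ further applications, all the remaining terms are supported at 0. ∎

## 4. Proof of Theorem B

The passage through an invariant random colouring and a measurable sample follows the scheme of [12].

**A random colouring.** Let $X\subset[k]^{\mathbb R^d}$ be the closure, in the product topology, of the set of all $c\circ T$ with $T$ a rigid motion. Every finite coloured configuration in a member of $X$ has a congruent copy in $c$.

Translations form an abelian group, so $X$ carries a translation-invariant Radon probability measure. Average it successively over the groups $K_j$, in the order defining $M^d$. Let $f_i(x)$ be the indicator that $x$ has colour $i$ in the resulting random colouring. By Proposition 7, each function
$$\varphi_i(x)=\mathbb E f_i(0)f_i(x)$$
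is tame. Lemma 6 gives $L^2$-continuous processes $g_i(x)$. As weak limits of the $f_i$, they satisfy $g_i\ge0$ and $\sum_ig_i=1$.

Call a coloured tuple $(x_j,i_j)_{j\le n}$ *null* if $\mathbb E\prod_jg_{i_j}(x_j)=0$.

**Absent simplices are null.** Let $x_1,\dots,x_n$ be affinely independent, with $n\le d$. Suppose that no rigid copy of this tuple has the colours $i_1,\dots,i_n$ in $c$. We show, by downward induction on $j$, that every rigid copy $(y_1,\dots,y_n)$ satisfies
$$\mathbb E\prod_{l\le j}f_{i_l}(y_l)\prod_{l>j}g_{i_l}(y_l)=0.\tag{8}$$
For $j=n$ this is the assumption.

Suppose that (8) holds for some $j\ge1$. There are rigid motions tending to the identity that fix $y_1,\dots,y_{j-1}$ and move $y_j$. For $j=1$, use translations. For $j\ge2$, use rotations about the affine span of $y_1,\dots,y_{j-1}$, which has codimension at least 2 and does not contain $y_j$.

Apply (8) to the moved tuples. The first $j-1$ factors are fixed. The $j$-th converges weakly to $g_{i_j}(y_j)$. The remaining factors are bounded and converge strongly. The limit is (8) for $j-1$. The case $j=0$ says that the tuple is null.

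**Lemma 8.** The processes $g_i$ have jointly measurable versions $G_i(x,\omega)$. For almost every $\omega$ there are measurable sets $C_1,\dots,C_k$ covering $\mathbb R^d$ such that $C_i=\{G_i(\cdot,\omega)>0\}$ a.e., and no null tuple has $x_j\in C_{i_j}$ for all $j$.

*Proof.* Jointly measurable versions with values in $[0,1]$ exist by $L^2$-continuity. For each sequence of colours, choose a countable dense set of null tuples. By Fubini's theorem, for almost every $\omega$ we have $\sum_iG_i=1$ a.e., and each chosen tuple satisfies
$$\prod_jG_{i_j}(x_j+h,\omega)=0\quad\text{for a.e. }h.\tag{9}$$
By continuity of translation in $L^1_{\rm loc}$, (9) extends to all null tuples.

Let $\mathcal U$ be an ultrafilter on $\mathbb R^d$ containing every measurable set of density 1 at the origin. Put
$$C_i=\big\{x:\{h:G_i(x+h,\omega)>0\}\in\mathcal U\big\}.$$
By the density theorem, $C_i=\{G_i>0\}$ a.e., so $C_i$ is Lebesgue measurable. Since $\mathcal U$ contains all conull sets, the $C_i$ cover $\mathbb R^d$, and (9) gives the last assertion. ∎

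Let $c'(x)$ be the least $i$ with $x\in C_i$. No null tuple occurs in $c'$, which proves Theorem B. Together with Section 2, this completes the proof of Theorem A. ∎

## 5. Proof of Theorem D

Place the bouquet through 0, with centres $u_1,\dots,u_n\in\mathbb C$ of modulus 1. Call $A\subset\mathbb C$ *saturated* if the following holds: whenever $|u|=1$ and each circle $S(x+uu_j)$ meets $A$, we have $x\in A$. A colouring has no bold copy only if all its classes are saturated.

**Lemma 9.** A saturated set $A$ is the whole plane in each of the following cases.

1. It contains a disc.
2. It is measurable and has positive measure.
3. It contains $x+uu_1,\dots,x+uu_n$ for some $x$ and some $|u|=1$.

*Proof.* (1) Suppose that $A$ contains the closed disc of radius $r<1$ about 0. Let $|x|=r$, and choose $u$ so that no $uu_j$ is parallel to $x$. Then
$$1-r<|x+uu_j|<1+r\quad\text{for all }j.$$
These inequalities persist when $x$ is perturbed, and they imply that each $S(x+uu_j)$ meets the disc. So $A$ contains the concentric disc of radius $r+\varepsilon$, where $\varepsilon>0$ depends only on $r$ and the bouquet. We can therefore move the original disc anywhere, in steps of length $\varepsilon$, while staying in $A$.

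(2) Let $|w|\le2$. As in [7], choose a unit $u$ with $|w-u|=1$. Then $x+wu_j\in S(x+uu_j)$ for all $j$. So if $x\notin A$, at least one of the points $x+wu_j$ is outside $A$. Integrating over $|w|\le r$, we see that the complement of $A$ occupies at least $1/n$ of $B(x,r)$, for every $r\le2$. For small $r$ this is impossible when $x$ is within distance $r$ of a fixed density point of $A$. Hence $A$ contains a disc.

(3) For every unit $v$, the circle $S(x+v+uu_j)$ passes through $x+uu_j$. Hence $S(x)\subset A$. Every unit circle through a point of $B(x,1)$ meets $S(x)$, so $B(x,1)\subset A$. ∎

Suppose that a finite colouring $c$ of the plane has no bold copy of the bouquet. Construct $f_i$ and $g_i$ as in Section 4. If $|u|=1$, $y_j\in S(x+uu_j)$ and $l\ne i$, then
$$\mathbb E\, f_l(x)\prod_jf_i(y_j)=0.$$
Slide the points $y_j$ along their circles, one at a time, and take weak limits. This replaces each $f_i(y_j)$ by $g_i(y_j)$. Then translate the whole tuple to replace $f_l(x)$ by $g_l(x)$. So all these tuples are null.

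It follows that, for almost every $\omega$, each set $C_i$ of Lemma 8 is saturated. One of them has positive measure, so by Lemma 9(2) it is the whole plane. The null tuples just found then force all the others to be empty. Thus, for almost every $\omega$, one function $G_i(\cdot,\omega)$ equals 1 a.e.

By Fubini's theorem and continuity, $\sum_i\mathbb E\,g_i(x)g_i(y)=1$ for all $x,y$. Hence $\sum_i\varphi_i\equiv1$. In other words, any two given points almost surely have the same colour in the random colouring.

In particular, $\{u_1,\dots,u_n\}$ is monochromatic in some member of $X$. So some class of $c$ contains a rigid copy of it. By Lemma 9(3), that class is the whole plane, and $c$ uses only one colour. ∎

## References

1. J. Bourgain, A Szemerédi type theorem for sets of positive density in $\mathbb R^k$, *Israel J. Math.* 54 (1986).
2. B. Bukh, Measurable sets with excluded distances, *Geom. Funct. Anal.* 18 (2008).
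3. J. Davies, Odd distances in colourings of the plane, *Geom. Funct. Anal.* 34 (2024).
4. J. Davies, Measurable obstructions for unmeasurable colourings, arXiv:2610.12301.
5. E. DeCorte, F. M. de Oliveira Filho, F. Vallentin, Complete positivity and distance-avoiding sets, *Math. Program.* 191 (2022).
6. K. J. Falconer, The realization of distances in measurable subsets covering $\mathbb R^n$, *J. Combin. Theory Ser. A* 31 (1981).
7. N. Frankl, T. Hubai, D. Pálvölgyi, Almost-monochromatic sets and the chromatic number of the plane, arXiv:1912.02604.
8. M. Koshelev, A. Kupavskii, V. Voronov, Ordinary and measurable colorings of Euclidean three-space, arXiv:2610.18907.
9. S. Li, Y. Su, Every $n$ points in the plane contain $(m_1+o(1))n$ points with no unit distance, arXiv:2610.15424.
10. O. Nechushtan, On the space chromatic number, *Discrete Math.* 256 (2002).
11. F. M. de Oliveira Filho, F. Vallentin, Fourier analysis, linear programming, and densities of distance avoiding sets in $\mathbb R^n$, *J. Eur. Math. Soc.* 12 (2010).
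12. OpenAI, The Euclidean plane is not five-colorable, preprint, September 2026, github.com/openai/math.
13. V. Voronov, A. Kanel-Belov, G. Strukov, D. Cherkashin, On the chromatic numbers of 3-dimensional slices, arXiv preprint, 2022.
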